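\documentclass[a4paper]{article}
\usepackage{amsmath, amsthm, amssymb, array}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\BC}{\mathbb{C}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BE}{\mathbb{E}}
\newcommand{\BK}{\mathbb{K}}
\newcommand{\p}{\mathbb{P}}
\newcommand{\CA}{\mathcal{A}}
\newcommand{\CB}{\mathcal{B}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\CD}{\mathcal{D}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CF}{\mathcal{F}}
\newcommand{\CG}{\mathcal{G}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CN}{\mathcal{N}}
\newcommand{\CO}{\mathcal{O}}
\newcommand{\CR}{\mathcal{R}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\Fm}{\mathfrak{m}}
\newcommand{\Mbar}{\overline{M}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pr}{\mathrm{pr}}
\newcommand{\kk}{\mathsf{k}}
\newcommand{\ee}{\mathsf{e}}
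\newcommand{\pp}{\mathsf{p}}
\newcommand{\GG}{\mathsf{G}}
\newcommand{\OO}{\mathsf{O}}
\newcommand{\RR}{\mathsf{R}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bt}{\mathbf{t}}

\begin{document}

\title{Gromov--Witten theory of Calabi--Yau fibrations: finite generation and holomorphic anomaly equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Oberdieck and Pixton proposed that the relative Gromov--Witten potentials of a Calabi--Yau fibration lie in a finitely generated ring of quasi-modular objects and satisfy holomorphic anomaly equations. We prove this for two classes of fibrations with fibers of any dimension: fibrations in complete intersections, and compactified Jacobians of families of integral locally planar curves with two marked points. The base is arbitrary, singular fibers are allowed, and the results are cycle-valued and hold in all genera.

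Both cases follow from a theorem on fixed loci of torus actions on Fano fibrations. After the action of one element of a finite-dimensional group, all potentials of such a fixed locus become algebraic functions. For compactified Jacobians the Fano fibration is a moduli space of parabolic symplectic sheaves of rank $2$.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents
\setcounter{section}{-1}

\section{Introduction}
\subsection{Holomorphic anomaly equations}
A \emph{Calabi--Yau fibration} is a surjective morphism
\[ \pi : X \to B \]
of non-singular connected projective varieties such that $K_X$ is numerically the pullback of a $\BQ$-divisor on $B$. Fix ample classes $L_1, \ldots, L_r$ on $X$ and write $q^{\beta} = \prod_i q_i^{L_i \cdot \beta}$. Let $\kk$ be a curve class on $B$, and assume $\kk \neq 0$ or $2g-2+n>0$. The \emph{relative potential} with insertions $\gamma_i \in H^{\ast}(X)$ is
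\[
\CC_{g,\kk}(\gamma_1, \ldots, \gamma_n)
= \sum_{\pi_{\ast} \beta = \kk} q^{\beta}\,
\pi_{\ast} \Big( [\Mbar_{g,n}(X,\beta)]^{\vir} \prod_i \ev_i^{\ast}(\gamma_i) \Big).
\]
It is a power series with values in the homology of $\Mbar_{g,n}(B,\kk)$.

Oberdieck and Pixton \cite[Sec.~0.3]{OP2} proposed that the predictions of \cite{BCOV} for Calabi--Yau threefolds extend to this setting:
\begin{enumerate}
\item[(i)] A single finitely generated ring of quasi-modular objects contains the coefficients of all relative potentials of $\pi$.
\item[(ii)] The dependence of the potentials on the non-modular generators is given by a recursion over the boundary of $\Mbar_{g,n}(B,\kk)$.
\end{enumerate}
They gave a precise conjecture for elliptic fibrations and left the case of K3 fibrations as a problem \cite[App.~B]{OP2}. In this paper we prove (i) and (ii) for fibers of arbitrary dimension in the two situations below.

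\subsection{Complete intersections and Jacobians} \label{Sub_results}
\textbf{(A) Complete intersections.}
Let $P \to B$ be a morphism of non-singular projective varieties. Let $A_j, A_j'$ for $j=1, \ldots, s$ be relatively nef line bundles on $P$, with $A_1$ and $A_1'$ relatively ample. Let $D_j \in |A_j + A_j'|$ be non-singular divisors which meet transversally, and assume $K_P + \sum_j D_j$ is pulled back from $B$. We take
\[ X = D_1 \cap \cdots \cap D_s \]
and assume it is connected and surjects onto $B$. Every non-singular family of quintic threefolds in a $\p^4$-bundle is an example. Degrees are measured against divisors on $P$.

\medskip \noindent
\textbf{(B) Compactified Jacobians.}
Let $\mathsf{C} \to B$ be a flat family of integral projective curves of arithmetic genus $h \geq 2$ with planar singularities. Let $p_1, p_2$ be disjoint sections in the smooth locus. We take for $X$ the relative moduli space of torsion-free sheaves $F$ of rank $1$ and degree $0$, and assume $X$ is non-singular. Degrees are measured against
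\[ \theta = -c_1\big( R\Gamma(F \oplus F^{\vee}) \big), \qquad \varpi = c_1(F_{p_1}) - c_1(F_{p_2}). \]
The family $y^2 = t^{2h+2} + a_2 t^{2h} + \ldots + a_{2h+2}$ is an example if $\dim B \leq h$ and the $a_i$ are general sections of the $i$-th powers of a very ample line bundle.

\medskip
In both cases we work with suitable ample classes $L_i$ which span the stated divisors modulo pullbacks from $B$.

\begin{thm} \label{Thm1}
Let $\pi$ be of type \textup{(A)} or \textup{(B)}. There is a change of variables $q_i = x_i \cdot (\text{unit of } \BC[[x]])$ and a finitely generated ring of convergent power series
\[ \BC[x_1, \ldots, x_r] \subset \CR \subset \BC[[x_1, \ldots, x_r]], \]
closed under all $q_i \frac{d}{dq_i}$, such that for all $g, \kk$ and $\gamma_1, \ldots, \gamma_n$
\[ \CC_{g,\kk}(\gamma_1, \ldots, \gamma_n) \in H_{\ast}(\Mbar_{g,n}(B,\kk)) \otimes \CR. \]
\end{thm}

The algebraic functions of $x$ play the role of modular functions. The remaining generators of $\CR$ are rational expressions in the periods of one algebraic flat connection, and exponentials of such expressions. For complete intersections in a projective bundle we have $r=1$, and up to a constant a power of $x$ is the standard coordinate on the base of the mirror family of the fiber (Proposition~\ref{Prop_mirror}).

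The anomaly is expressed by correspondences over $B$. Let $\mathfrak{g}$ be the finite-dimensional Lie algebra of polynomials
\[ \xi(z) = \sum_{k \geq 0} \xi_k z^k, \qquad \xi_k \in H_{2(\dim X + k)}(X \times_B X), \qquad \xi(z) + \xi(-z)^t = 0, \]
where $t$ exchanges the two factors. We put $\CE_{\xi} = (\xi(\psi) + \xi(\psi')^t)/(\psi + \psi')$, where $\psi, \psi'$ are the cotangent line classes at the branches of a node. Let $\iota$ and $j$ be the non-separating and separating gluing maps to $\Mbar_{g,n}(B,\kk)$.

\begin{thm} \label{Thm2}
For every derivation $\T$ of $\CR$ with $\T x_1 = \ldots = \T x_r = 0$ there are $\xi \in \mathfrak{g} \otimes \CR$ and $\eta \in H^2(B) \otimes \CR$ such that for all $g, \kk$ and $\gamma_1, \ldots, \gamma_n$
\begin{align*}
\T\, \CC_{g,\kk}(\gamma_1, \ldots, \gamma_n) =
& -\frac{1}{2} \iota_{\ast} \CC_{g-1,\kk}(\gamma_1, \ldots, \gamma_n, \CE_{\xi}) \\
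& -\frac{1}{2} \sum_{\substack{g = g_1 + g_2,\ \kk = \kk_1 + \kk_2 \\ \{1, \ldots, n\} = S_1 \sqcup S_2}}
j_{\ast} \big( \CC_{g_1,\kk_1} \boxtimes \CC_{g_2,\kk_2} \big)(\gamma_{S_1}, \CE_{\xi}, \gamma_{S_2}) \\
& + \sum_{i=1}^{n} \CC_{g,\kk}(\gamma_1, \ldots, \xi(\psi_i) \gamma_i, \ldots, \gamma_n) \\
& + \big( \eta \cdot \kk - (2g-2+n) \epsilon \big)\, \CC_{g,\kk}(\gamma_1, \ldots, \gamma_n),
\end{align*}
where $\xi(z) \one = \epsilon \one$. An element of $\CR$ is annihilated by all such $\T$ if and only if it is algebraic over $\BC(x)$.
\end{thm}

For an elliptic fibration the choice $\xi = -2z [X \times_B X]$, $\eta = 0$ gives the right-hand side of \cite[Conj.~2]{OP2}. Theorem~\ref{Thm2} says that every derivation of $\CR$ over $\BC[x]$ acts by a matrix action, as envisaged in \cite[App.~A]{OP2}.

\subsection{Fano hosts and the proof}
A \emph{Fano host} of $\pi$ is a non-singular projective variety $Y \to B$ with relatively ample $-K_Y$ and a fiberwise $\BC^{\ast}$-action which has $X$ as a fixed component. The precise definition is in Section~\ref{Sub_host}. We also need a condition on the mirror map, called admissibility. It is automatic if the $L_i$ and the divisors on $B$ span the N\'eron--Severi space of $X$.

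Let $\GG$ be the algebraic group with Lie algebra $\mathfrak{g}$ defined in Section~\ref{Sub_degrees}. It acts by a sum over stable graphs on \emph{theories}, which are collections of classes of the same shape as the potentials. Our main result is the following.

\begin{thm} \label{Thm3}
Let $\pi$ be a Calabi--Yau fibration with an admissible Fano host. After a change of variables $q_i = x_i \cdot (\text{unit})$ there exist
\begin{itemize}
\item a finitely generated ring $\OO \subset \BC[[x]]$ of algebraic power series,
\item a theory $\CB$ with coefficients in $\OO$,
\item an element $\RR \in \GG(\BC[[x]])$ and a character $\pp : H_2(B,\mathbb{Z}) \to \BC[[x]]^{\times}$,
\end{itemize}
such that, with $\RR \one = \epsilon(\RR) \one$, we have for all $g,n,\kk$
\begin{equation} \label{main}
\CC_{g,n,\kk} = \epsilon(\RR)^{-(2g-2+n)}\, \pp^{\kk}\, (\RR^{\ast} \CB)_{g,n,\kk}.
\end{equation}
Moreover, the conclusions of Theorems~\ref{Thm1} and~\ref{Thm2} hold for $\pi$.
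\end{thm}

The proof has four steps. The equivariant potentials of $Y$ are polynomials for dimension reasons. By localization they are a graph sum in twisted potentials of the fixed components. The summand belonging to $X$ is cut out by an algebraic projector. Finally, the potentials of $X$ are the leading terms of this summand for a filtration, and the shift operator of $Y$ shows that the filtration is algebraic.

Theorems~\ref{Thm1} and~\ref{Thm2} then follow by constructing hosts. In case (A) we use a fiber product of conic bundles. In case (B) we use a moduli space of rank $2$ sheaves, in which $X$ appears as the locus of the sheaves $F \oplus F^{\vee}$.

\subsection{Earlier work}
Table~\ref{table} lists the closest results.

\begin{table}[h!]
\centering
\begin{tabular}{| p{4.3cm} | p{1.2cm} | p{5.2cm} |}
\hline
Geometry & Base & Result \\
\hline \hline
$E \times B$ & any & quasi-modular forms and HAE, cycle-valued \cite{OP1} \\ \hline
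Rational elliptic surface, Schoen threefold & $\p^1$ & quasi-Jacobi forms and HAE, numerical \cite{OP2} \\ \hline
Quintic, some weighted hypersurfaces & point & explicit generators and HAE \cite{CGL1, CGL2, GJR, Lei} \\ \hline
Twisted theories modelling cubic and quartic fibrations & $\p^1, \p^2$ & rational in explicit series \cite{Lho} \\ \hline
\textbf{Complete intersections} & \textbf{any} & \textbf{finite generation and HAE, cycle-valued} \\ \hline
\textbf{Compactified Jacobians} & \textbf{any} & \textbf{finite generation and HAE, cycle-valued} \\ \hline
\end{tabular}
\caption{Results on (i) and (ii). HAE stands for holomorphic anomaly equation. The last two rows are Theorems~\ref{Thm1} and~\ref{Thm2}.}
\label{table}
\end{table}

For smooth families of abelian varieties, Oberdieck \cite{Ob} conjectures quasi-modularity and an anomaly equation, and proves them in genus $2$ after tautological projection.

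Several ideas are taken from elsewhere. Organizing localization as an $R$-matrix action is due to Givental \cite{Gi2}, see \cite{CGT} for toric bundles and \cite{MM, FL} for general actions and master spaces. Deducing finite generation from degree bounds on a positive master space is the strategy of Chang, Guo and Li for the quintic \cite{CGL1}. We use shift operators as in the work of Iritani \cite{Ir1, Ir2}. The view of quasi-modular objects as functions on a space of frames follows \cite{AMSY, CI}. The name `Fano host' is borrowed from a related notion for derived categories \cite{KKLL}. The host in case (B) is a master space in the sense of Thaddeus \cite{Th} for the variation of parabolic weights \cite{BH}. Sheaves with a bilinear form on singular curves were studied by Sorger \cite{So} and Faltings \cite{Fa}.

We do not bound the degrees or the poles of the algebraic functions in $\OO$. In particular we do not prove the sharp conjectures of \cite{OP2, Ob}. In case (B) we expect $j(q)$ to be algebraic over $\BC(x)$, where $q$ measures the degree against the principal polarization, but we do not prove this. Fibrations without a Fano host are not covered.

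\subsection{Overview of the paper}
Section~\ref{Sec_theories} sets up the matrix action over a base. Section~\ref{Sec_loc} contains the localization formula. In Section~\ref{Sec_alg} we prove Theorem~\ref{Thm3}. The hosts for (A) and (B) are constructed in Sections~\ref{Sec_ci} and~\ref{Sec_jac}.

\subsection{Conventions}
Homology has complex coefficients, and the dimension of a class is its complex dimension. Apart from the insertions $\gamma_i$ above, all classes are even. A curve or a divisor is \emph{vertical} if it maps to a point of $B$ or does not dominate $B$, respectively. We write $[\, \cdot \,]_+$ for the part of a Laurent series with non-negative exponents in all of the variables $z,w$. We put $\partial_i = x_i \frac{d}{dx_i}$.

\section{Theories over a base} \label{Sec_theories}
\subsection{Correspondences}
Let $X \to B$ be a morphism from a non-singular projective variety, possibly disconnected. Two homology classes on spaces which map to $X$ can be \emph{contracted}: cap their product with the Thom class of the diagonal of $X$. The result lives on the fiber product over $X$. Contraction makes
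\[ \CA_X = H_{\mathrm{even}}(X \times_B X) \]
a finite-dimensional associative algebra \cite[Sec.~2.7]{CG}. Its unit is the diagonal, and transposition $a \mapsto a^t$ is an anti-involution. The algebra acts on $H^{\ast}(X)$. It contains the even cohomology of $X$ by pushforward along the diagonal.

A \emph{theory} $\Omega$ on $X$ is a collection of $S_n$-invariant classes
\[ \Omega_{g,n,\kk} \in H_{\mathrm{even}}\big( \Mbar_{g,n}(B,\kk) \times_{B^n} X^n \big) \]
with coefficients in some $\BC$-algebra, one for each $(g,n,\kk)$ with $\kk \neq 0$ or $2g-2+n>0$. The pushforwards of $\sum_{\beta} q^{\beta} [\Mbar_{g,n}(X,\beta)]^{\vir}$ form a theory $\CC$. Capping it with $\gamma_1, \ldots, \gamma_n$ and projecting gives the relative potentials.

If two legs of a theory are contracted with a class in $\CA_X$, the result is supported where the two markings have the same image in $B$. The markings can then be glued. This is the meaning of the insertion $\CE_{\xi}$ in Theorem~\ref{Thm2}, and the reason we work with $\CA_X$ in place of $\mathrm{End}\, H^{\ast}(X)$.

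\subsection{The matrix action}
A series $R(z) \in \CA_X[[z]]$ is \emph{unitary} if $R(z) R(-z)^t = 1$. Then
\[ V_R(z,w) = \frac{1 - R(z) R(w)^t}{z+w} \]
is a power series. We define $(R^{\ast} \Omega)_{g,n,\kk}$ as a sum over the stable graphs of $\Mbar_{g,n}(B,\kk)$, weighted by the inverse orders of their automorphism groups. Place $\Omega$ at each vertex, $R(\psi)$ at each leg (acting on the insertion) and $V_R(\psi, \psi')$ at each edge, then contract and glue. The $\psi$-classes are those of the moduli spaces of maps to $B$. For fixed $(g,n,\kk)$ only finitely many terms occur.

For a unit $c$ and a character $\pp$ of $H_2(B,\mathbb{Z})$, let $(c,\pp) \cdot \Omega$ be the theory $c^{2g-2+n} \pp^{\kk} \Omega_{g,n,\kk}$. This rescaling commutes with $R^{\ast}$.

Let $\pr$ forget the last factor $X$, and let $p$ be the flat map which forgets the last marking of a map to $B$. We say $\Omega$ has a \emph{unit of size $c$} if
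\[ \pr_{\ast} \Omega_{g,n+1,\kk} = c\, p^{\ast} \Omega_{g,n,\kk}, \qquad \pr_{\ast} \Omega_{0,3,0} = c \in \CA_X. \]
The theory $\CC$ has a unit of size $1$. The following facts are familiar when $B$ is a point \cite[Sec.~2]{PPZ}.

\begin{lemma} \label{Lemma_action}
\textup{(a)} $(R R')^{\ast} \Omega = R'^{\ast} R^{\ast} \Omega$.

\textup{(b)} If $\Omega$ has a unit of size $c$ and $R(z) \one = \epsilon \one$ for a scalar $\epsilon$, then $R^{\ast} \Omega$ has a unit of size $\epsilon c$.
\end{lemma}
\begin{proof}
(a) Insert graphs into vertices and use $V_{RR'} = V_R + R(z) V_{R'} R(w)^t$.

(b) Under $\pr_{\ast}$ the decoration of the last leg becomes $\epsilon$. Consider the graphs in which its vertex stays stable without it. They give $\epsilon c\, p^{\ast} R^{\ast} \Omega$ plus corrections from comparing $\psi$ with $p^{\ast} \psi$. A half-edge decorated by $f(\psi)$ gives the correction $(f(\psi) - f(0))/\psi$. The remaining graphs have the last leg on a trivalent vertex of genus and degree $0$. They cancel the corrections at legs and at edges, because
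\begin{gather*}
\frac{R(z) - R(0)}{z} + V_R(z,0) R(0) = 0, \\
\frac{V_R(z,w) - V_R(0,w)}{z} + \frac{V_R(z,w) - V_R(z,0)}{w} + V_R(z,0) V_R(0,w) = 0. \qedhere
\end{gather*}
\end{proof}

\subsection{Degrees} \label{Sub_degrees}
Let now $\pi : X \to B$ be a Calabi--Yau fibration. A class in $\CA_X$ of dimension $\dim X - k$ has \emph{degree} $k$. We give $z$ degree $1$ and all scalars degree $0$. Let
\[ \CF^p \subset \CA_X((z)) \]
be the series whose terms have degree at least $p$. For $a \in \CF^0$ we write $\bar{a}$ for the part of degree $0$.

The unitary elements of $\CA_X[z]$ of degree $0$ form a linear algebraic group $\GG$ with Lie algebra $\mathfrak{g}$. For degree reasons every $R \in \GG$ satisfies $R \one = \epsilon(R) \one$ for a character $\epsilon$.

The virtual dimension $\mathrm{vd}$ of $\Mbar_{g,n}(X,\beta)$ depends only on $g,n$ and $\kk = \pi_{\ast} \beta$. We give the component of $\Omega_{g,n,\kk}$ of dimension $\mathrm{vd} - k$ degree $k$. Degrees add up in the graph sum. Hence, if $\Omega$ has only components of degree $\geq 0$ and $R \in \CF^0$, then $R^{\ast} \Omega$ has only components of degree $\geq 0$ and
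\begin{equation} \label{leading}
\overline{R^{\ast} \Omega} = \bar{R}^{\ast}\, \overline{\Omega}.
\end{equation}

\section{Localization on a Fano host} \label{Sec_loc}
\subsection{Definition} \label{Sub_host}
A \emph{Fano host} of $\pi$ consists of a non-singular projective variety $\rho : Y \to B$, an action of $\BC^{\ast}$ on $Y$ preserving $\rho$, and ample linearized line bundles $L_1, \ldots, L_r$ on $Y$, such that:
\begin{enumerate}
\item[(a)] $-K_Y$ is $\rho$-ample.
\item[(b)] $X$ is a component of the fixed locus $Z = Y^{\BC^{\ast}}$, and $\rho, L_i$ restrict to $\pi, L_i$.
\item[(c)] The weight of $L_1$ on $X$ differs from its weights on the other components of $Z$.
\end{enumerate}
We also fix a character $\chi_0 : H_2(Y,\mathbb{Z}) \to \BC^{\ast}$ which is trivial on $H_2(X,\mathbb{Z})$. It will be trivial except in Section~\ref{Sub_adm}. Let $\lambda$ be the equivariant parameter and put
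\[ Q^{\beta} = \chi_0(\beta) \prod_i x_i^{L_i \cdot \beta}, \qquad \Lambda = \BC[\lambda^{\pm 1/2}][[x]], \qquad \Fm = (x_1, \ldots, x_r). \]

Let $i : Z \to Y$ be the inclusion, $N$ the normal bundle and $e_N$ its equivariant Euler class. Fix a square root of $e_N$. By the localization theorem we may identify theories and correspondences on $Z$ with equivariant ones on $Y$, by applying $i_{\ast}( e_N^{-1/2}\, \cdot\, )$ in every factor. This identification respects contraction and transposition, and we use it throughout. We give a class of dimension $k$ on $F \times_B F'$, for components $F,F'$ of $Z$, the degree $\frac{1}{2}(\dim F + \dim F') - k$. Let $\deg$ be the corresponding derivation of $\CA_Z$.

Let $\Omega^Y$ be the theory defined by the equivariant classes $Q^{\beta} [\Mbar_{g,n}(Y,\beta)]^{\vir}$.

\begin{lemma} \label{Lemma_poly}
Every $\Omega^Y_{g,n,\kk}$ has coefficients in $\BC[\lambda^{\pm 1/2}, x]$.
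\end{lemma}
\begin{proof}
The equivariant homology of $\Mbar_{g,n}(B,\kk) \times_{B^n} Y^n$ vanishes above the dimension of this space. So $c_1(Y) \cdot \beta$ is bounded for the classes which contribute. By (a) finitely many curve classes over $\kk$ satisfy the bound.
\end{proof}

\subsection{Genus zero}
We regard a class on a space of two-pointed vertical curves as a correspondence, with input at the first marking and output at the second. Define
\[ M(z) = 1 + \sum_{\beta \neq 0 \text{ vertical}} Q^{\beta}\, \ev_{\ast} \frac{[\Mbar_{0,2}(Y,\beta)]^{\vir}}{-z - \psi_2}. \]
By localization each coefficient of $M$ in $x$ is a rational function of $z$. We always expand at $z=0$.

The class $\psi_1 + \psi_2$ is the sum of the boundary divisors which separate the two markings. With the splitting axiom this gives
\begin{equation} \label{twopoint}
\sum_{\beta \neq 0 \text{ vertical}} Q^{\beta}\, \ev_{\ast} \frac{[\Mbar_{0,2}(Y,\beta)]^{\vir}}{(-z-\psi_2)(-w-\psi_1)} = \frac{1 - M(z) M(w)^t}{z+w} = V_M(z,w).
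\end{equation}
In particular $M$ is unitary. For an equivariant divisor class $D$ let
\[ D \star = D + \sum_{\beta \text{ vertical}} (D \cdot \beta)\, Q^{\beta}\, \ev_{\ast} [\Mbar_{0,2}(Y,\beta)]^{\vir}. \]
The sum is finite as in Lemma~\ref{Lemma_poly}. In the next lemma, operators act on series with values in $\CA_Z$, and elements of $\CA_Z$ act by left multiplication.

\begin{lemma} \label{Lemma_operators}
There is a series $\Gamma$ whose restriction to each component $F$ of $Z$ is a monomial in $x$ times a unit of $H^{\mathrm{even}}(F)[\lambda^{\pm 1/2}][[z]]$, with the following property. The conjugates $M^{-1}( \,\cdot\, ) M$ of the operators
\[ \partial_i - \frac{L_i}{z}, \qquad \BE = z \partial_z + \lambda \partial_{\lambda} + \deg + \frac{c_1(Y)}{z}, \qquad \Gamma e^{z \partial_{\lambda}} \]
are polynomial in $x$. The first conjugate is $\partial_i - (L_i \star)/z$.
\end{lemma}
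\begin{proof}
The last claim is the quantum differential equation. Before specializing the Novikov variables, $M$ is homogeneous of degree $0$ if $\lambda$ has degree $1$ and $Q^{\beta}$ has degree $c_1(Y) \cdot \beta$. Combining this with the quantum differential equation in the direction $c_1(Y)$ gives
\[ M^{-1} \BE M = z \partial_z + \lambda \partial_{\lambda} + \deg + (c_1(Y) \star)/z. \]

For the third operator consider the $Y$-bundle over $\p^1$ associated to the action. It maps to $B$. Take its stable sections which map to a point of $B$, with markings over $0$ and $\infty$. Their equivariant virtual classes push forward to $Y \times_B Y$. The generating series, composed with $\lambda \mapsto \lambda + z$, is the vertical part of the shift operator. It is polynomial in $x$ as in Lemma~\ref{Lemma_poly}.

By \cite[Thm.~3.14]{Ir1}, with $z$ replaced by $-z$, the shift operator equals $M^{-1} \Gamma e^{z \partial_{\lambda}} M$. Here $\Gamma|_F$ is a monomial in $Q$ times a product of powers of terms $\alpha + m \lambda + k z$, where $\alpha$ is a Chern root of the part of $N$ of weight $m \neq 0$. The proof in \cite{Ir1} is a localization. Its fixed loci are fiber products over $Z$ of two spaces of rational curves in $Y$. In vertical classes these map to $Y \times_B Y$, so the identity holds for correspondences. Our normalization by $e_N^{1/2}$ only changes $\Gamma$ by a unit of the same kind.
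\end{proof}

\subsection{The graph sum}
Restrict the cohomology class $M(z) \one$ to $Z$ and put
\[ \bt(z) = \big[ z - z M(z) \one \big]_+ \Big|_Z \ \in\ H^{\mathrm{even}}(Z) \otimes \Fm \Lambda[[z]]. \]
By the string equation, $\bt$ is the regular part of $\sum Q^{\beta} \ev_{\ast} \big( [\Mbar_{0,1}(Y,\beta)]^{\vir} / (-z-\psi) \big)$, summed over vertical classes. Consider the twisted classes
\begin{equation} \label{twisted}
\sum_{\beta, m} \frac{Q^{\beta}}{m!}\, \frac{[\Mbar_{g,n+m}(Z,\beta)]^{\vir}}{e(R\Gamma(f^{\ast} N))}
\prod_{i \leq n} \ev_i^{\ast} e_N^{1/2} \prod_{i > n} \ev_i^{\ast} \bt(\psi_i),
\end{equation}
where $f$ is the universal map. Forgetting the last $m$ markings and pushing forward gives a theory $\Omega^Z$. For $(g,n) = (0,2)$ and vertical $\beta$, let $\langle\!\langle \varphi(\psi_1, \psi_2) \rangle\!\rangle$ be the correspondence obtained by capping \eqref{twisted} with $\varphi$. Define
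\[ S(z) = 1 + \Big\langle\!\!\Big\langle \frac{1}{z - \psi_1} \Big\rangle\!\!\Big\rangle. \]
This is a series in $z^{-1}$ which preserves each component of $Z$. As in \eqref{twopoint},
\begin{equation} \label{twopointS}
\Big\langle\!\!\Big\langle \frac{1}{(z - \psi_2)(w - \psi_1)} \Big\rangle\!\!\Big\rangle = \frac{S(z)^t S(w) - 1}{z+w},
\end{equation}
and $S$ is unitary.

\begin{prop} \label{Prop_loc}
The product $R = SM$ is a unitary power series in $z$, congruent to $1$ modulo $\Fm$, and
\[ \Omega^Y = R^{\ast} \Omega^Z. \]
\end{prop}
\begin{proof}
We apply the virtual localization formula \cite{GP}. Let $f : C \to Y$ be a fixed stable map. A component of $C$ which does not map to $Z$ is called \emph{moving}. It covers an orbit closure, so it is rational, vertical and has at most two special points. Its cotangent lines at these points have non-zero weight. All moving components are contracted by the stabilization of $\rho \circ f$.

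A \emph{core} is a connected component of $f^{-1}(Z)$ which is not contracted to a point by this stabilization. The rest of $C$ consists of vertical trees of rational curves, attached to the cores along moving components. There are three kinds:
\begin{itemize}
\item tails, attached once and without marking;
\item legs, attached once and with one marking;
\item bridges, attached twice and without marking.
\end{itemize}
The cores, legs and bridges form a stable graph of $\Mbar_{g,n}(B,\kk)$. The fixed locus with a given graph is a fiber product, over copies of $Z$, of spaces of stable maps to $Z$ and spaces of trees.

The trees are parametrized by those fixed components of $\Mbar_{0,1}(Y,\beta)$ and $\Mbar_{0,2}(Y,\beta)$ on which the attaching markings have non-zero cotangent weight. Smoothing an attaching node contributes $1/(-z-\psi)$, where $z$ is the cotangent line class of the core. This factor is regular at $z=0$ if $\psi$ has non-zero weight. Otherwise it has only negative powers of $z$. The sum over trees is therefore the regular part of the sum over all fixed components. So tails contribute $\bt$, legs contribute $[M]_+$ and bridges contribute $[V_M]_+$. The term $1$ of $M$ accounts for markings which lie on a core.

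The same analysis applies to $M$ itself. If the output marking is not on a moving component, let the core be the connected component of $f^{-1}(Z)$ containing it. We obtain, with $M_+ = [M]_+$ acting on the input,
\[ M(z) = M_+(z) + \Big\langle\!\!\Big\langle \frac{M_+(\psi_1)}{-z-\psi_2} \Big\rangle\!\!\Big\rangle = S(z)^{-1} \big[ S(z) M_+(z) \big]_+. \]
The second equality holds for any power series in place of $M_+$. It suffices to check it for $1/(w-z)$, where it is \eqref{twopointS}. Hence $R = SM$ has no pole at $z=0$.

It remains to pass from the class $\psi_i$ of a core to the class $\bar{\psi}_i$ pulled back from the moduli space of maps to $B$. The difference is the virtual divisor where the $i$-th point lies on a contracted vertical rational tree, which may carry tails. As in \cite{KM}, iterating this relation replaces an insertion $\varphi(\psi_i)$ by $[S \varphi]_+(\bar{\psi}_i)$. Since $S$ is a series in $z^{-1}$, we have $[S [\varphi]_+]_+ = [S \varphi]_+$. So legs become $[SM]_+ = R$, and bridges become
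\[ \big[ S(z) V_M(z,w) S(w)^t \big]_+ = \Big[ \frac{S(z) S(w)^t - 1}{z+w} \Big]_+ + V_R(z,w) = V_R(z,w). \qedhere \]
\end{proof}

\subsection{The leading term}
Let $\Omega^X$ and $S_X$ be the parts of $\Omega^Z$ and $S$ on $X$. From now on $\lambda$ is a scalar, so it has degree $0$ for the filtration $\CF$.

For $u \in \Fm \Lambda$ define $\bt'$ on $X$ by
\[ \bt'(z) - z = \big[ e^{u/z} (\bt(z) - z) \big]_+. \]
By the string equation, replacing $\bt$ by $\bt'$ in \eqref{twisted} does not change $\Omega^X$, and it replaces $S_X$ by
\[ S' = e^{-u/z} S_X. \]
By Hensel's lemma there is a unique $u$ for which $\bt'(0)$ has no component in $H^0(X)$. For this choice
\begin{equation} \label{tau}
\bt'(z) - z = I \cdot (\tau - z) + (\text{terms of degree} \geq 2)
\end{equation}
with $I \in 1 + \Fm \Lambda$ and $\tau \in H^2(X) \otimes \Fm \Lambda$.

Let $N_m$ be the part of $N|_X$ of weight $m$, and put $\chi(\beta) = \prod_m m^{-c_1(N_m) \cdot \beta}$. We call the host \emph{admissible} if, for some $\chi_0$ and at $\lambda = 1$,
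\begin{itemize}
\item the coefficients of $\tau$ are numerically combinations of the $L_i$ and of divisors on $B$;
\item $\chi(\beta)$ depends only on $\pi_{\ast} \beta$ and the $L_i \cdot \beta$, for $\beta$ in the group generated by the curve classes of $X$.
\end{itemize}
In this case there are variables $q_i = x_i \cdot (\text{unit})$ and a character $\pp$ such that
\begin{equation} \label{mirrormap}
Q^{\beta} \chi(\beta) e^{\tau \cdot \beta} = q^{\beta} \pp^{-\pi_{\ast} \beta}
\end{equation}
for all curve classes on $X$. Up to constant factors, $q_i / x_i$ and the values of $\pp$ are exponentials of linear functions of $\tau$.

\begin{prop} \label{Prop_lead}
We have $S' \in \CF^0$ and $\bar{S}' \one = \one + \tau/z + \ldots$. The theory $\Omega^X$ has only components of degree $\geq 0$. If the host is admissible, then at $\lambda = 1$
\[ \overline{\Omega^X} = (c, \pp^{-1}) \cdot \CC \]
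for a unit $c \in \BC[[x]]$.
\end{prop}
\begin{proof}
An extra marking raises the dimension by $1$, and all terms of $\bt'$ have degree at least $1$. This gives the degree bounds. In the leading part we may replace the Euler classes by their scalar parts and $\bt'$ by its part $I \tau + (1-I) z$ of degree $1$. Let $e_0$ be the scalar part of $e_N|_X$ at $\lambda=1$. By Riemann--Roch the Euler classes contribute $e_0^{g-1+n/2} \chi(\beta)$. By the divisor and dilaton equations the extra markings contribute $I^{-(2g-2+n)} e^{\tau \cdot \beta}$. So $c = e_0^{1/2}/I$. The formula for $\bar{S}' \one$ is the string equation.
\end{proof}

\section{Algebraicity} \label{Sec_alg}
\subsection{Overview}
An element of $\Lambda$ is \emph{algebraic} if it is algebraic over $\BC(\lambda, x)$. Its derivatives are then algebraic, and its value at $\lambda^{1/2} = 1$ is algebraic over $\BC(x)$. A Laurent series in $z$ is algebraic if all of its coefficients are. An operator is algebraic if it preserves algebraic series.

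We first split off the summand $\Omega^X$ from $\Omega^Y$ by an algebraic matrix. We then correct the matrix so that it respects the filtration $\CF$.

\subsection{The projector}
Let $\ee \in \CA_Z$ be the diagonal of $X$, so that $\ee \CA_Z \ee = \CA_X$.

\begin{lemma} \label{Lemma_G}
There is a unitary $G \in \CA_Z[[z]]$, with coefficients in a finitely generated ring of algebraic elements of $\Lambda$, such that $MG$ commutes with $\ee$.
\end{lemma}
\begin{proof}
Since $S$ commutes with $\ee$, the idempotent
\[ \Pi = M^{-1} \ee M = R^{-1} \ee R = \Pi_0 + \Pi_1 z + \ldots \]
is a power series. It satisfies $\Pi(-z)^t = \Pi(z)$, and by Lemma~\ref{Lemma_operators}
\begin{equation} \label{Pi}
z \partial_1 \Pi = [L_1 \star, \Pi].
\end{equation}
By condition (c) and Hensel's lemma, the characteristic polynomial of $L_1 \star$ on $\CA_Z$ is a product of two coprime monic factors. Modulo $\Fm$, the first has only the weight of $L_1$ on $X$ as a root. Let $\OO'$ be generated over $\BC[\lambda^{\pm 1/2}, x]$ by the coefficients of both factors and the inverse of their resultant. This ring consists of algebraic elements and is stable under $\partial_1$.

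The spectral projector of the first factor is a polynomial in $L_1 \star$ over $\OO'$. It commutes with $\Pi_0$ by \eqref{Pi} and agrees with it modulo $\Fm$. So the two idempotents are equal. Decompose $\Pi_k$ into blocks with respect to $\Pi_0$. The equation $\Pi^2 = \Pi$ expresses the diagonal blocks through $\Pi_1, \ldots, \Pi_{k-1}$. On the off-diagonal blocks $[L_1 \star, \,\cdot\,]$ is invertible over $\OO'$, so \eqref{Pi} expresses them through $\partial_1 \Pi_{k-1}$. Hence all $\Pi_k$ are defined over $\OO'$.

We take the standard intertwiner of two nearby projectors,
\[ G = \big( \Pi \ee + (1-\Pi)(1-\ee) \big) \big( 1 - (\Pi - \ee)^2 \big)^{-1/2}. \]
It is unitary and satisfies $G \ee = \Pi G$. The constant term $a$ of the square root is congruent to $1$ modulo $\Fm$ and is algebraic by Hensel's lemma. The higher terms are found by inverting $b \mapsto ab + ba$. So all coefficients of $G$ lie in a finitely generated algebraic extension of $\OO'$.
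\end{proof}

Put $A = \ee R G \ee \in \CA_X \otimes \Lambda[[z]]$. This series is unitary. By Proposition~\ref{Prop_loc} we have $G^{\ast} \Omega^Y = (RG)^{\ast} \Omega^Z$. Since $RG$ commutes with $\ee$, a connected graph with a leg on $X$ has all its vertices on $X$. Lemmas~\ref{Lemma_poly} and~\ref{Lemma_G} therefore give the following.

\begin{lemma} \label{Lemma_block}
The classes $(A^{\ast} \Omega^X)_{g,n,\kk}$ with $n \geq 1$ all have coefficients in one finitely generated ring of algebraic elements. \qed
\end{lemma}

\subsection{The filtration}
The series $A$ is transcendental in general. We show that the lattice $A^{-1} \CF^0$ is nevertheless algebraic.

\begin{prop} \label{Prop_filt}
Set $\lambda = 1$. There is a unitary $A' \in \CA_X[[z]]$, with coefficients in a finitely generated ring of algebraic power series, such that $A A'^{-1} \in \CF^0$.
\end{prop}
\begin{proof}
Put $\Psi = S'^{-1} A$. This is a unit of $\CA_X \otimes \Lambda((z))$, because $S'$ and its inverse $S'(-z)^t$ lie in $\CF^0$. We have
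\begin{equation} \label{Phi}
\ee M G \ee = e^{-u/z} \Psi.
\end{equation}
Determinants and traces below are taken on $\CA_X$, and $\nu = \dim \CA_X$.

\medskip \noindent
\textbf{Step 1.} We keep $\lambda$ variable and extract a derivation from the shift operator. Divide $\Gamma$ by its monomial on $X$. By Lemmas~\ref{Lemma_operators} and~\ref{Lemma_G} and by \eqref{Phi}, the operators
\begin{equation} \label{twoops}
\Psi^{-1} \Big( z \partial_z + \lambda \partial_{\lambda} + \deg + \frac{a}{z} \Big) \Psi, \qquad \Psi^{-1} \gamma\, e^{z \partial_{\lambda}} \Psi
\end{equation}
are algebraic, where
\[ a = c_1(Y)|_X + u - \lambda \partial_{\lambda} u, \qquad \gamma = \Gamma|_X \cdot \exp\Big( \frac{u(\lambda) - u(\lambda + z)}{z} \Big). \]
Both $a$ and $\gamma$ lie in the commutative ring $\mathsf{H} = H^{\mathrm{even}}(X) \otimes \Lambda[[z]]$. Let $\gamma_0 \in \Lambda^{\times}$ be the part of $\gamma$ of degree $0$. The matrix $\Psi(\lambda)^{-1} \gamma \Psi(\lambda + z)$ of the second operator has determinant $\gamma_0^{\nu} + O(z)$. So $\gamma_0$ is algebraic.

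The operator $\gamma_0^{-1} \gamma\, e^{z \partial_{\lambda}} - 1$ maps $\CF^p$ to $\CF^{p+1}$. Hence the logarithm of
\[ U = \gamma_0^{-1} \Psi^{-1} \gamma\, e^{z \partial_{\lambda}} \Psi \]
converges $z$-adically and is algebraic. By the Baker--Campbell--Hausdorff formula
\[ \log U = \Psi^{-1} (z \partial_{\lambda} + b) \Psi \quad \text{for some } b \in \mathsf{H}. \]
Subtract $\frac{\lambda}{z} \log U$ from the first operator in \eqref{twoops}. The result
\[ \Psi^{-1} \big( z \partial_z + \deg + (a - \lambda b)/z \big) \Psi \]
is algebraic and $\Lambda$-linear. We now set $\lambda = 1$.

\medskip \noindent
\textbf{Step 2.} Write $(a-b)/z = a_{-1}/z + a_0 + a'$, where $a_{-1}, a_0$ are scalars and $a'$ lies in $z^{-1} H^2(X) + \CF^1$. The operator of Step 1 is $z \partial_z$ plus a matrix of trace
\[ \nu a_{-1}/z + \nu a_0 + (\text{an integer}) + O(z). \]
So $a_{-1}$ and $a_0$ are algebraic, and hence so is
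\[ \BK = \Psi^{-1} (z \partial_z + \deg + a') \Psi. \]
Extend scalars to the fraction field $\hat{K}$ of $\BC[[x]]$, and let $K \subset \hat{K}$ be the subfield of algebraic elements. The operator $\BK$ preserves the lattices
\[ \CG^p = \Psi^{-1} \CF^p = A^{-1} \CF^p, \]
and its only eigenvalue on $\CG^p / \CG^{p+1}$ is $p$.

Let $\CL = \sum_{k \geq 0} \BK^k (\CA_X \otimes \hat{K}[[z]])$. It is contained in some $\CG^p$, so it is a lattice. It is stable under $\BK$ and defined over $K$. For large $m$ we have $z^m \CL \subset \CG^0 \subset z^{-m} \CL$. Then $\CG^0 / z^m \CL$ is the sum of the generalized eigenspaces of $\BK$ on $z^{-m} \CL / z^m \CL$ for the non-negative integers. Therefore $\CG^0$ is defined over $K$.

\medskip \noindent
\textbf{Step 3.} Choose $m \geq 1$ such that $z^m \CA_X[[z]]\, \CG^0 \subset \CF^0$. Consider the following conditions on a series $A'$ modulo $z^m$:
\[ A'(z) A'(-z)^t \equiv 1 \bmod z^m, \qquad A' \CG^0 \subset \CF^0. \]
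By Step 2 they are finitely many polynomial equations over $K$. After clearing denominators their coefficients are algebraic power series. The series $A$ is a solution over $\BC[[x]]$. By Artin approximation \cite[Thm.~1.10]{Ar} there is a solution in algebraic power series.

Write this solution as $A'_0 \exp(\alpha)$ modulo $z^m$, where $\alpha$ is a polynomial in $z$ without constant term and $\alpha(z) + \alpha(-z)^t = 0$. Define $A' = A_0' \exp(\alpha)$. Since $A^{-1} \in \CG^0$, we have $A' A^{-1} \in \CF^0$. This element is unitary, so its inverse lies in $\CF^0$ as well.
\end{proof}

\subsection{Proof of Theorem~\ref{Thm3}}
\subsubsection{The formula}
Set $\lambda = 1$. Put $W = A A'^{-1}$ and $\RR = \bar{W}^{-1} \in \GG(\BC[[x]])$. By Lemma~\ref{Lemma_block} and Proposition~\ref{Prop_filt}, the classes of
\[ W^{\ast} \Omega^X = (A'^{-1})^{\ast} A^{\ast} \Omega^X \]
with $n \geq 1$ have coefficients in a finitely generated ring $\OO$ of algebraic power series. The same holds for their parts of degree $0$. By \eqref{leading} and Proposition~\ref{Prop_lead} these are the classes of
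\[ \CB' = \bar{W}^{\ast} \big( (c, \pp^{-1}) \cdot \CC \big). \]
By Lemma~\ref{Lemma_action}, $\CB'$ has a unit of size $\kappa = c / \epsilon(\RR)$. Since $\kappa = \pr_{\ast} \CB'_{0,3,0}$, we have $\kappa \in \OO$. We adjoin its inverse. The map $p^{\ast}$ is injective by the divisor or the dilaton equation. Hence the classes of $\CB'$ with $n=0$ also have coefficients in $\OO$. Formula \eqref{main} holds with $\CB = (\kappa^{-1}, 1) \cdot \CB'$.

\subsubsection{Periods}
By Lemma~\ref{Lemma_operators} and \eqref{Phi}, the conjugate of $\partial_i - L_i/z$ by $e^{-u/z} S'^{-1} W$ is algebraic. The weight of $L_i$ and the factor $e^{-u/z}$ only contribute in degree $-1$. Take the part of degree $0$ and set $z=1$. With $\mathsf{Y} = \RR \bar{S}'$ and the non-equivariant classes $L_i$ we obtain
\begin{equation} \label{connection}
\mathsf{Y} (\partial_i - L_i) \mathsf{Y}^{-1} = \partial_i + \omega_i
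\end{equation}
with $\omega_i$ algebraic. We enlarge $\OO$ so that it is \'etale over $\BC[x]$ and contains the coefficients of the $\omega_i$.

Thus $\mathsf{Y} \prod_i x_i^{L_i}$ is a fundamental solution of an algebraic flat connection with logarithmic poles along $x_i = 0$. We call the coefficients of $\mathsf{Y}$ its \emph{periods}. They converge, since $\mathsf{Y}$ is a formal solution of a system with a regular singularity.

At $z=1$ the element $\RR$ has degrees $\leq 0$ and $\bar{S}' - 1$ has degrees $>0$. So $\mathsf{Y} = \RR \bar{S}'$ is a Gauss decomposition in the unit group of $\CA_X$. The coefficients of $\RR$ and $\bar{S}'$ are therefore rational functions of the periods, regular at $x=0$. By Proposition~\ref{Prop_lead} the same holds for $\tau$.

\subsubsection{The ring}
Let $\CR$ be generated over $\OO$ by the coefficients of $\RR$, the values of $\pp$, and the inverse of the unit $\det(\partial_i \log q_j)$. It is finitely generated and consists of convergent series. By \eqref{main} it contains the coefficients of all potentials.

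By \eqref{connection} we have
\[ \RR^{-1} \partial_i \RR + \RR^{-1} \omega_i \RR = -(\partial_i \bar{S}') \bar{S}'^{-1} - \bar{S}' L_i \bar{S}'^{-1}. \]
The right side has positive degrees, while $\RR^{-1} \partial_i \RR$ has degrees $\leq 0$. So $\partial_i \RR$ has coefficients in $\CR$. Applying the part of degree $1$ to $\one$ shows that $\partial_i \tau$ has coefficients in $\CR$. By \eqref{mirrormap} the ring $\CR$ is then stable under the $\partial_i$, and hence under the $q_i \frac{d}{dq_i}$. This is the conclusion of Theorem~\ref{Thm1}.

\subsubsection{The anomaly equation}
Let $\T$ be a derivation of $\CR$ which annihilates the $x_i$. It annihilates all algebraic elements, so $\T \CB = 0$. Put $\xi = \RR^{-1} \T \RR$ and define $\eta$ by $\T \pp^{\kk} = (\eta \cdot \kk) \pp^{\kk}$. By Lemma~\ref{Lemma_action}(a), $\T (\RR^{\ast} \CB)$ is the coefficient of $\delta$ in $(1 + \delta \xi)^{\ast} \RR^{\ast} \CB$, where $\delta^2=0$. Only graphs with at most one edge contribute, and $V_{1 + \delta \xi} = -\delta \CE_{\xi}$. Differentiating \eqref{main} gives the equation of Theorem~\ref{Thm2}.

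If $f \in \CR$ is transcendental over $\BC(x)$, some $\BC(x)$-linear derivation of the fraction field of $\CR$ does not annihilate $f$. A non-zero multiple of it preserves $\CR$. This proves the last claim of Theorem~\ref{Thm2}. \qed

\section{Complete intersections} \label{Sec_ci}
\subsection{The host}
Let $\pi$ be of type (A), and let $f_j$ be the equation of $D_j$. Let $\tilde{P} \to P$ be the fiber product of the $2s$ bundles $\p(A_j \oplus \CO)$ and $\p(A_j' \oplus \CO)$, with coordinates $[u_j : w_j]$ and $[u_j' : w_j']$. Let $E_j = \{ w_j = 0 \}$ and $E_j' = \{ w_j' = 0 \}$. Define
\[ Y = \{\, u_j u_j' = f_j w_j w_j' \ \text{ for } j = 1, \ldots, s \,\} \subset \tilde{P}. \]
We let $\BC^{\ast}$ act with weight $k_j$ on $u_j$ and $-k_j$ on $u_j'$, for general integers $k_j$. We choose ample classes $L_i$ on $\tilde{P}$ whose restrictions to the section $\{ u = u' = 0 \} \cong P$ span the divisors of $P$ modulo those of $B$.

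\begin{prop} \label{Prop_ci}
$Y$ is an admissible Fano host of $\pi$.
\end{prop}
\begin{proof}
The $j$-th conic bundle is smooth over $P$ except along $u_j = u_j' = f_j = 0$. Since the $D_j$ are transversal, $Y$ is non-singular. The locus $u = u' = 0$ is a fixed component isomorphic to $X$. Every other fixed component lies in some $E_j$ or $E_j'$. These are the source and the sink of the action on the $j$-th conic bundle, where an ample class has extremal weight. So condition (c) holds for general $k_j$.

By adjunction, modulo pullbacks from $B$,
\[ -K_Y = \sum_j (E_j + E_j' + A_j + A_j'). \]
The divisors $E_j$ and $E_j'$ are disjoint on $Y$. Their normal bundles are $-A_j$ and $-A_j'$. So the $j$-th summand has degree at least $\min(A_j \cdot C, A_j' \cdot C)$ on every irreducible vertical curve $C$. Hence $-K_Y - \delta A_1$ is relatively nef for small $\delta > 0$. Also $-K_Y$ is ample over $P$, so $-K_Y + m A_1$ is ample over $B$ for large $m$. Therefore $-K_Y$ is ample over $B$.

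The equations of $Y$ are sections of relatively nef line bundles on $\tilde{P}$. These have no $H^1$ on vertical rational curves. By the functoriality of the virtual class \cite{KKP}, the class $M(z) \one$ is restricted from $\tilde{P}$. So $\bt|_X$ and $\tau$ are restricted from $P$. The bundles $N_m$ are sums of the $A_j$ and $A_j'$. Hence the host is admissible.
\end{proof}

With Theorem~\ref{Thm3} this proves Theorems~\ref{Thm1} and~\ref{Thm2} in case (A).

\subsection{The mirror map}
Assume $P$ is a $\p^{\ell-1}$-bundle with hyperplane class $H$, and $\pi$ has fibers of positive dimension. Let $a_j, a_j'$ be the fiber degrees of $A_j, A_j'$, and let $d_j = a_j + a_j'$. Define $I_0, I_1$ by
\begin{equation} \label{Ifunction}
\sum_{d \geq 0} y^d\, \frac{\prod_j \prod_{l=1}^{d_j d} (d_j H + lz)}{\prod_{l=1}^{d} (H + lz)^{\ell}} = I_0(y) + I_1(y) \frac{H}{z} + \ldots.
\end{equation}
We take $r=1$ and $L_1 = mH + \sum_j (E_j + E_j')$ modulo $B$, for large $m$.

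\begin{prop} \label{Prop_mirror}
Up to a root of unity, $q^m = y \exp(I_1(y)/I_0(y))$, where $y$ is a non-zero constant multiple of $x^m$.
\end{prop}
\begin{proof}
We may compute on a smooth fiber $Y_b$. It is a nef complete intersection in a toric variety, so the mirror theorem \cite{Gi1, Co} applies. A non-zero class with $c_1(Y) \cdot \beta = 0$ is negative on $E_1$ and $E_1'$. Its term in the $I$-function is divisible by $E_1 E_1'$ and vanishes on $Y_b$. So $M(-z) \one$ equals the $I$-function up to a factor $\exp(\text{scalar}/z)$.

On $X_b$ only the classes with $e_j = E_j \cdot \beta \geq 0$ and $e_j' = E_j' \cdot \beta \geq 0$ contribute. With $(\alpha)_k = \prod_{l=1}^k (\alpha + lz)$, the $I$-function restricts to
\[ \sum_{d, e, e' \geq 0} \frac{x^{md}}{(H)_d^{\ell}} \prod_j
\frac{(x/z)^{e_j + e_j'}\ (d_j H)_{d_j d + e_j + e_j'}}{e_j!\, e_j'!\, (k_j \lambda + a_j H)_{a_j d + e_j}\, (-k_j \lambda + a_j' H)_{a_j' d + e_j'}}. \]
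This series has degrees $\geq 0$. In degree $0$ and at $\lambda = 1$, the last two factors become $k_j^{a_j d + e_j} (-k_j)^{a_j' d + e_j'}$. The terms with a fixed value $e_j + e_j' > 0$ then cancel. What remains is \eqref{Ifunction} with $y = x^m \prod_j k_j^{-a_j} (-k_j)^{-a_j'}$. By \eqref{tau} we get $\tau|_{X_b} = (I_1/I_0) H$, and the claim follows from \eqref{mirrormap}.
\end{proof}

\section{Compactified Jacobians} \label{Sec_jac}
\subsection{Symplectic sheaves}
Let $\pi$ be of type (B). It is flat and projective with integral fibers \cite{AIK, AK}. So every vertical divisor on $X$ is pulled back from $B$. Since $X$ is non-singular, the general curve of the family is smooth. It follows that $K_X$ is pulled back from $B$. We write $X_n \cong X$ for the compactified Jacobian of degree $n$.

A \emph{symplectic sheaf} on a fiber $C$ of $\mathsf{C} \to B$ is a torsion-free sheaf $E$ of rank $2$ with an alternating isomorphism $E \to E^{\vee}$. On a smooth curve this is an $\mathrm{SL}_2$-bundle. Let $\CN \to B$ be the stack of symplectic sheaves and put
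\[ \Theta = -c_1(R\Gamma(E)). \]
The curve $C$ is Gorenstein, so duality is exact on torsion-free sheaves. A saturated subsheaf $F \subset E$ of rank $1$ is isotropic, and $E/F \cong F^{\vee}$. The Rees construction gives a map $[\mathbb{A}^1/\BC^{\ast}] \to \CN$ which degenerates $E$ to $F \oplus F^{\vee}$.

\begin{lemma} \label{Lemma_smooth}
The stack $\CN$ is smooth, and $K_{\CN} + 4 \Theta$ is rationally a pullback from $B$.
\end{lemma}
\begin{proof}
Smoothness is an open condition, so it suffices to check it at $E = F \oplus F^{\vee}$. Let $\CD$ be the deformation functor of the singular germs of $C$. Let $\CD_F$ and $\CD_E$ be the deformation functors of these germs together with $F$, respectively with the symplectic sheaf $E$. Away from the singular points the sheaves are torsors under a smooth group on an affine curve. Hence $X$ and $\CN$ are formally smooth over $B \times_{\CD} \CD_F$ and $B \times_{\CD} \CD_E$ respectively. The functor $\CD_F$ is smooth \cite{FGS}.

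We claim $\CD_E$ is smooth. A deformation of $E$ over an Artin ring has, on the ambient surface germ, a minimal presentation by a square matrix $\mu$. Its dual is presented by $\mu^t$. Lift the form to a map of presentations and antisymmetrize the lift. By minimality it is an isomorphism, so we may take $\mu$ alternating. The Pfaffian of $\mu$ is an equation of the deformed curve away from the singular point, hence everywhere. Conversely, every alternating deformation of $\mu$ presents a symplectic sheaf on the curve defined by its Pfaffian; compare \cite{Be}. Alternating matrices lift, which proves the claim.

The fiber product $B \times_{\CD} \CD_F$ is smooth. It has the expected dimension because the general curve is smooth. So $B$ is transverse to $\CD_F \to \CD$. This map factors through $\CD_E$. Hence $B$ is transverse to $\CD_E \to \CD$, and $\CN$ is smooth. The degeneration to $F \oplus F^{\vee}$ also shows that every component of $\CN$ dominates $B$, so $\CN$ is irreducible.

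The canonical class of the stack of $\mathrm{SL}_2$-bundles on a smooth curve is $-4\Theta$. It remains to show that a vertical prime divisor $D \subset \CN$ is the preimage of a divisor in $B$. The equation of $D$ does not vanish at a general $F \oplus F^{\vee}$ with $F \in X_n$. So the automorphism group $\BC^{\ast}$ acts with weight $0$ on $\CO(D)$ at all $F \oplus F^{\vee}$. The equation of $D$ is therefore constant along Rees degenerations:
\[ E \in D \quad \Longleftrightarrow \quad F \oplus F^{\vee} \in D. \]
The right-hand condition defines a vertical divisor on $X_n$, which is a union of fibers. Every $E$ has saturated rank $1$ subsheaves of all sufficiently negative degrees. So $D$ is the union of the fibers over a divisor.
\end{proof}

\subsection{The moduli space}
Let $\CN^{ss} \subset \CN$ be the locus where $E$ is semistable.

\begin{lemma} \label{Lemma_proj}
$\CN^{ss}$ has a good moduli space $\mathsf{N}$ which is projective over $B$, and $\Theta$ is relatively ample on $\mathsf{N}$.
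\end{lemma}
\begin{proof}
The stack $\CN^{ss}$ is affine over the stack of semistable sheaves. So it has a good moduli space which is affine over Simpson's moduli space \cite{Si}. Since $\det E$ is trivial on the smooth locus of the curve, Simpson's polarization pulls back to a positive multiple of $\Theta$. It suffices to show that a family over the fraction field of a discrete valuation ring extends after base change. Then the affine map is finite.

Let $t$ be a uniformizer. Call a flat extension \emph{good} if its special fiber is semistable. Good extensions exist after base change. Duals and sums of good extensions are good, because semistable sheaves of a fixed slope form an abelian category closed under extensions. After scaling we have a good $E$ with $t^m E^{\vee} \subset E \subset E^{\vee}$. If $m \geq 2$, then $E + t^{m-1} E^{\vee}$ satisfies the same with $m-1$. If $m=1$, then $E + t^{1/2} E^{\vee}$ is self-dual.
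\end{proof}

We will also use the following consequence of Simpson's construction. Consider a family of torsion-free sheaves on a fixed integral curve, parametrized by a smooth complete curve. Assume its determinant is trivial over general points of the fixed curve. Then
\begin{equation} \label{nef}
\deg \Theta \geq 0 \quad \text{if the general member is semistable.}
\end{equation}
Indeed, an invariant section on the Quot scheme which does not vanish at the general member gives a non-zero section of a positive multiple of $\Theta$.

\subsection{The host}
Let $\CY \to \CN^{ss}$ be the bundle which parametrizes lines
\[ \ell_1 \subset E_{p_1}, \qquad \ell_2 \subset E_{p_2}, \qquad \ell \subset \ell_1 \oplus \ell_2. \]
Let $h_i = -c_1(\ell_i)$, and let $\Sigma_i$ be the divisor $\ell = \ell_i$. Then $\Sigma_1 - \Sigma_2 = h_1 - h_2$. The relative anticanonical class
\[ \mathsf{A} = 2h_1 + 2h_2 + \Sigma_1 + \Sigma_2 \]
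is ample over $\CN^{ss}$. It restricts to $3h_1 + h_2$ on $\Sigma_1$ and to $h_1 + 3h_2$ on $\Sigma_2$. Let $Y$ be the GIT quotient of $\CY$ over $\mathsf{N}$ with respect to $\mathsf{A}$. It is projective over $\mathsf{N}$, and $\mathsf{A}$ is ample over $\mathsf{N}$. We let $\BC^{\ast}$ act on $\ell$ by scaling the summand $\ell_1$.

The one-parameter degenerations within $\CN^{ss}$ correspond to saturated subsheaves $F \subset E$ of rank $1$ and degree $0$. For any saturated $F$ put $\epsilon_i = 1$ if $F_{p_i} = \ell_i$, and $\epsilon_i = -1$ otherwise. By the Hilbert--Mumford criterion a point of $\CY$ is semistable if and only if
\begin{itemize}
\item no $F$ of degree $0$ has $\epsilon_1 = \epsilon_2 = 1$, and
\item if the point lies on $\Sigma_i$, no $F$ of degree $0$ has $\epsilon_i = 1$.
\end{itemize}
The weights $3\epsilon_1 + \epsilon_2$ and $\epsilon_1 + 3\epsilon_2$ never vanish, so semistable points are stable.

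\begin{prop} \label{Prop_jac}
$Y$ is a Fano host of $\pi$, with $L_1 = 4\Theta + \mathsf{A}$ and $L_2 = 5\Theta + \mathsf{A}$ modulo sufficiently ample classes on $B$.
\end{prop}
\begin{proof}
\textbf{Smoothness.} Let $\varphi$ be an automorphism of a stable point and $c$ its eigenvalue on $\ell$. If $\varphi \neq c$, the kernel of $\varphi - c$ is a saturated subsheaf of rank $1$ and degree $0$. It contains $\ell_i$ if the point lies on $\Sigma_i$, and both lines otherwise. This contradicts stability, so $\varphi = \pm 1$. By Lemma~\ref{Lemma_smooth}, $Y$ is non-singular and
\[ -K_Y = 4 \Theta + \mathsf{A} \]
modulo $B$. The classes $\Theta$, $h_1 + h_2$ and $\Sigma_i$ descend to integral classes on $Y$.

\medskip \noindent
\textbf{The fixed locus.} The divisors $\Sigma_1, \Sigma_2$ are fixed. Any other point is fixed if and only if $(E, \ell_1, \ell_2)$ has a one-parameter group of automorphisms which acts differently on $\ell_1$ and $\ell_2$. This means
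\[ E = F \oplus F^{\vee}, \qquad \ell_1 = F_{p_1}, \qquad \ell_2 = F^{\vee}_{p_2} \]
for a unique $F \in X$. All these points are stable. So $X$ maps bijectively, hence isomorphically, onto a third fixed component. Over smooth curves its normal bundle is
\begin{equation} \label{normal}
H^1\big(F^{-2}(-p_1)\big) \oplus H^1\big(F^{2}(-p_2)\big),
\end{equation}
and the two summands have opposite weights $\pm 1$. The $\Sigma_i$ are the source and the sink, so condition (c) holds for every ample class.

\medskip \noindent
\textbf{Ampleness.} By Lemma~\ref{Lemma_proj}, $m \Theta + \mathsf{A}$ is ample over $B$ for large $m$. It therefore suffices to show that $3 \Theta + \mathsf{A}$ is nef over $B$. A vertical curve in $Y$ lifts, after a finite cover, to a family of stable points on a fixed curve $C$. Put $(m_1, m_2) = (3,1)$ if it lies in $\Sigma_1$, $(1,3)$ if it lies in $\Sigma_2$, and $(2,2)$ otherwise. In each case
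\[ \deg \mathsf{A} \geq \deg(m_1 h_1 + m_2 h_2). \]

Let $\tilde{C} \to C$ be a cyclic cover of degree $6$, totally ramified over $p_1, p_2$ and unramified over the singular points. We modify the pullback of $E$ over $p_i$. Let $w$ be a local coordinate on $\tilde{C}$, and let $v_1, v_2$ be a local basis of $E$ with $v_1(p_i) \in \ell_i$. Let $\tilde{E}$ be generated there by $w^{-m_i} v_1$ and $w^{m_i} v_2$. This is independent of the basis because $m_i \leq 3$. A saturated $F \subset E$ induces a saturated subsheaf of $\tilde{E}$ of degree
\[ 6 \deg F + m_1 \epsilon_1 + m_2 \epsilon_2, \]
and this is $\leq 0$ by stability. The maximal destabilizing subsheaf of $\tilde{E}$ would be Galois invariant, hence of this form. So $\tilde{E}$ is semistable. The modification adds $m_i$ copies of $\ell_i$ and removes $m_i$ copies of $\ell_i^{-1}$. By \eqref{nef},
\[ 0 \leq \deg \Theta(\tilde{E}) = \deg \big( 6 \Theta + 2 m_1 h_1 + 2 m_2 h_2 \big) \leq 2 \deg(3\Theta + \mathsf{A}). \qedhere \]
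\end{proof}

\subsection{Admissibility} \label{Sub_adm}
We have $\Theta|_X = \theta$ and $\mathsf{A}|_X = -2\varpi$. So $L_1, L_2$ span $\theta, \varpi$ modulo $B$. The variety $X$ usually has further divisors. A symmetry shows that they do not enter the mirror map.

\begin{prop} \label{Prop_adm}
The host $Y$ is admissible, with $\chi_0(\beta) = \sqrt{-1}^{\,(\Sigma_1 - \Sigma_2) \cdot \beta}$.
\end{prop}
\begin{proof}
A divisor on $X$ is determined modulo $B$ by its restriction to the locus of smooth curves. So we work over this locus. There $Y$ is pulled back from a smooth projective family over $\mathcal{M}_{h,2}$. The definition of $\tau$ makes sense in Chow groups, and vertical virtual classes commute with base change. Hence $\tau$ is pulled back from the universal Jacobian over $\mathcal{M}_{h,2}$.

By \cite{FV} the Picard group of the universal Picard stack is generated, modulo the base, by determinants of cohomology and by Deligne pairings with the sections. So the rational Picard group of the universal Jacobian is spanned modulo the base by
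\[ \theta, \qquad \varpi, \qquad \zeta = \big\langle F,\ \omega_C\big( (1-h)(p_1 + p_2) \big) \big\rangle. \]

Let $\sigma$ exchange the labels $1$ and $2$. On $Y$ it fixes $\Theta$ and $\mathsf{A}$, exchanges $\Sigma_1$ and $\Sigma_2$, and inverts the action of $\BC^{\ast}$. On the Jacobian it sends $(p_1, p_2, F)$ to $(p_2, p_1, F^{\vee})$. So it fixes $\theta$ and $\varpi$ and sends $\zeta$ to $-\zeta$.

Group the vertical classes $\beta$ by their degrees against $\Theta$, $h_1 + h_2$, $\Sigma_1$ and $\Sigma_2$. By homogeneity
\[ \tau = \sum_{\beta} \tau_{\beta}\, Q^{\beta} \lambda^{-c_1(Y) \cdot \beta} \]
with $\tau_{\beta}$ independent of $\lambda$. Since $\sigma$ sends $\lambda$ to $-\lambda$, we get $\sigma^{\ast} \tau_{\beta} = (-1)^{c_1(Y) \cdot \beta} \tau_{\sigma \beta}$. On the other hand $c_1(Y) \equiv \Sigma_1 - \Sigma_2$ modulo $2$, so our choice of $\chi_0$ gives $Q^{\sigma \beta} = (-1)^{c_1(Y) \cdot \beta} Q^{\beta}$. Hence $\tau$ is invariant under $\sigma$. It lies in the span of $\theta$ and $\varpi$ modulo $B$.

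Finally, $\chi(\beta) = (-1)^{c_1(N_{-1}) \cdot \beta}$. Normalize the universal sheaf $F$ along $p_1$. The first summand of \eqref{normal} is then $H^1(F^{-2}(-p_1))$, of rank $h$, twisted by a line bundle of class $\pm \varpi$. The class $\delta(k) = c_1(R\Gamma(F^k))$ is quadratic in $k$, so $\delta(-2) = 3\delta(-1) + \delta(1)$ modulo $B$. The first Chern class of this summand is therefore $\theta + h \varpi$ modulo $2$ and modulo $B$. By symmetry the same holds for the second summand. So $\chi(\beta)$ depends only on $\theta \cdot \beta$, $\varpi \cdot \beta$ and $\pi_{\ast} \beta$.
\end{proof}

Propositions~\ref{Prop_jac} and~\ref{Prop_adm} and Theorem~\ref{Thm3} prove Theorems~\ref{Thm1} and~\ref{Thm2} in case (B). \qed

\end{document}
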